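\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=30mm]{geometry}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}

\title[Inelastic collapse]{On the inelastic collapse of hard balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $n$ identical hard balls in $\R^d$ colliding with restitution coefficient $r>0$. We prove that if $1-r\leq \frac12 n^{-3/2}$ then the number of collisions is bounded by a constant depending only on $n$, so inelastic collapse is impossible. If $d\geq 2$ and $1-r\geq 26n^{-3/2}$ then a ring of $n$ balls can collapse. Thus the critical value of $1-r$, known to be of order $1/n$ on the line, is of order $n^{-3/2}$ in every higher dimension. We also show that viscoelastic balls in $\R^d$ never collapse, for any $n$ and $d$, and that their evolution is defined for all positive times for almost every initial condition.
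\end{abstract}

\maketitle

\section{Introduction}\label{se:intro}

Hard balls that lose energy when they collide may undergo infinitely many collisions in finite time. This is called inelastic collapse. In this article we will

(i) show that nearly elastic balls cannot collapse in any dimension, and bound the number of their collisions,

(ii) construct collapsing rings, and so determine the order of magnitude of the threshold for collapse in dimensions $d\geq2$,

(iii) prove that no number of balls can collapse if the restitution coefficient tends to 1 at small impact speeds, and

(iv) deduce that in cases (i) and (iii) almost every initial condition has a global evolution.

All balls will have mass 1 and radius 1, and will move freely between collisions. Suppose that two balls with centers $x^i,x^j$ and velocities $v^i,v^j$ touch, and let $\nu=(x^i-x^j)/2$. They collide if the \emph{impact speed} $w=-(v^i-v^j)\cdot\nu$ is positive. Their new velocities are
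\begin{align}\label{eq:law}
v^i+\tfrac12(1+r)w\,\nu,\qquad v^j-\tfrac12(1+r)w\,\nu,
\end{align}
where $r\in[0,1]$ is the \emph{restitution coefficient}. The collision is elastic if $r=1$.

\subsection{Review of existing results}

A finite family of elastic balls in $\R^d$ has finitely many collisions \cite{Vas}. Burago, Ferleger and Kononenko \cite{BFK} bounded their number by $(32n^{3/2})^{n^2}$, and Burdzy \cite{Bur} gave a bound of the form $n^{c_dn}$. Burdzy and Duarte \cite{BD} found a proof of finiteness based on the monotonicity of the momentum carried by the balls in a half-space. Alexander \cite{Ale} proved that the elastic evolution is globally defined for almost every initial condition.

Collapse was discovered on the line \cite{SK,BM,MY92}. Let $r_c(n,d)$ be the supremum of those constants $r$ for which some evolution of $n$ balls in $\R^d$ collapses. It is known that $r_c(3,1)=7-4\sqrt3$; see \cite{MY92,CGM}. The upper and lower bounds of Benedetto and Caglioti \cite{BC} show that $1-r_c(n,1)$ is of order $1/n$. Another construction of collapse on the line is in \cite{CKZ}.

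Much less is known for $d\geq2$. The case of three balls was analyzed by Zhou and Kadanoff \cite{ZK} and by Dolmaire and Vel\'azquez \cite{DV1}. As far as we know, it has not even been shown that $r_c(n,d)<1$ when $n\geq4$ and $d\geq2$. In the planar simulations of \cite{MY94} the collapsing discs form nearly straight chains. For this reason collapse is usually regarded as an essentially one-dimensional phenomenon; see the recent accounts in \cite{DH,CD}.

In more realistic models, $r$ is a function of the impact speed and $r(w)\to1$ as $w\to0$. The standard example is that of viscoelastic balls, for which
\begin{align}\label{eq:visco}
r(w)+\gamma\, w^{1/5}r(w)^{3/5}=1
\end{align}
with a constant $\gamma>0$; see \cite{AL}. Such laws are believed to prevent collapse, and they are used in simulations for that purpose. The only proof that we know of is for three balls on a line or a circle \cite{GSB}; see also \cite[Sect.~1.3]{DH}.

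The inelastic version of Alexander's theorem is stated as an open problem in \cite{DV1,DH}, collapse being the main obstacle. It was proved in \cite{DV2} for a different planar model, in which every inelastic collision removes a fixed amount of energy.

\subsection{New results}

We assume throughout that $n\geq3$, and we let $D=\min(n,4^d)$. In our first result the restitution coefficient may vary from one collision to another in an arbitrary way.

\begin{theorem}\label{th:bound}
Consider $n$ balls in $\R^d$, $d\geq1$. If $r\geq 1-\frac12n^{-3/2}$ at every collision then the total number of collisions is less than $n^{9Dn}$. In particular, there is no collapse.
\end{theorem}

This bound has the same form as the elastic bounds in \cite{BFK,Bur}. The next theorem shows that the exponent $3/2$ cannot be improved when $d\geq2$.

\begin{theorem}\label{th:ring}
Suppose that $d\geq2$ and $r$ is a constant with $0<r\leq 1-26n^{-3/2}$. Then there is an evolution of $n$ balls in $\R^d$ with infinitely many collisions in finite time. At each moment before the collapse, at most one pair of balls is in contact.
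\end{theorem}

\begin{corollary}\label{co:rc}
For all $d\geq2$ and $n\geq9$,
\begin{align*}
\tfrac12\, n^{-3/2}\leq 1-r_c(n,d)\leq 26\,n^{-3/2}.
\end{align*}
\end{corollary}

So, as $r\to1$, the least number of balls that can collapse is of order $(1-r)^{-2/3}$ for $d\geq2$, while it is of order $(1-r)^{-1}$ for $d=1$. In particular, the threshold is not determined by straight chains. In our example the balls form a slowly shrinking ring, and a single pulse runs around it. We do not find the best constant in Corollary \ref{co:rc}, and we do not claim that the collapsing initial conditions have positive measure.

Let $\bv(0)\in\R^{dn}$ be the vector of initial velocities.

\begin{theorem}\label{th:visco}
Consider $n$ balls in $\R^d$, $d\geq1$. Suppose that for some $w_*>0$ we have $r\geq1-\frac12n^{-3/2}$ at all collisions with impact speed $w\leq w_*$. Then the total number of collisions is less than
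\begin{align*}
\left(1+2n^{3/2}|\bv(0)|/w_*\right)n^{9Dn}.
\end{align*}
In particular, if $r(w)\to1$ as $w\to0$ then every evolution of any finite number of balls has finitely many collisions.
\end{theorem}

Granular gases are often studied in a periodic box. The following result has no low density assumption.

\begin{theorem}\label{th:torus}
Fix $n$ and $d$. For all but finitely many $L>4$ there is $\eps_L>0$ with the following property. If for some $w_*>0$ we have $r\geq1-\eps_L$ at all collisions with $w\leq w_*$, then $n$ balls in $\R^d/L\Z^d$ cannot collapse.
\end{theorem}

\begin{corollary}\label{co:alex}
Let $r:(0,\infty)\to(0,1]$ be such that $w\mapsto wr(w)$ has a continuous positive derivative. Suppose that $r(w)\geq1-\frac12n^{-3/2}$ for all small $w$. Then for Lebesgue almost every initial condition, the evolution of $n$ balls in $\R^d$ is defined for all $t\geq0$, at most one pair is in contact at any time, and collision times do not accumulate. The same holds on the tori of Theorem \ref{th:torus} if $r(w)\geq1-\eps_L$ for all small $w$.
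\end{corollary}

The corollary covers constant $r$ close to 1. It also covers the law \eqref{eq:visco}, for all $n$, $d$ and $\gamma$.

The proof of Theorem \ref{th:bound} is built on the idea of \cite{BD}. The monotonicity of momentum in half-spaces needs only that collisions push the balls apart, so it survives the loss of energy. In a quantitative form, it shows that nearly elastic balls keep a fixed fraction of their energy. One can then split the family according to velocities and use induction on the number of balls, as in \cite{BD}. That paper, however, assumes conditions under which collision times do not accumulate, and this is the very point in question here. Theorem \ref{th:local} supplies the missing estimate.

Section \ref{se:notation} fixes the notation and Section \ref{se:functional} introduces the monotone functional. Collisions in a short time interval are counted in Section \ref{se:local}. Theorems \ref{th:bound} and \ref{th:visco} are proved in Section \ref{se:number}. Section \ref{se:ring}, which is independent of Sections \ref{se:functional}--\ref{se:number}, contains the proof of Theorem \ref{th:ring}. Theorem \ref{th:torus} and Corollary \ref{co:alex} are proved in Section \ref{se:global}.

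\section{Assumptions and notation}\label{se:notation}

Elements of $\R^{dn}$ will be written as $\by=(y^1,\dots,y^n)$. For a pair $e=(i,j)$ with $i<j$, let $y^e=y^i-y^j$. Note that $|y^e|\leq\sqrt2\,|\by|$.

We will work with finitely many collisions at a time, so that nothing has to be assumed about the existence of the evolution.

\begin{definition}
A \emph{collision sequence} of length $N$ consists of times $t_1\leq\dots\leq t_N$, pairs $e_1,\dots,e_N$, numbers $r_1,\dots,r_N\in[0,1]$, vectors $\bv_0,\dots,\bv_N\in\R^{dn}$ and a continuous path $\bx:[t_1,t_N]\to\R^{dn}$ with the following properties.

(A1) We have $|x^e(t)|\geq2$ for all $e$ and $t$.

(A2) The velocity of $\bx$ on $(t_k,t_{k+1})$ is $\bv_k$.

(A3) For $k=1,\dots,N$ we have $|x^{e_k}(t_k)|=2$. If the \emph{contact vector} $\bz_k\in\R^{dn}$ is defined by $\bz_k\cdot\by=\frac12x^{e_k}(t_k)\cdot y^{e_k}$ for all $\by$, then
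\begin{align*}
w_k:=-\bz_k\cdot\bv_{k-1}>0,\qquad \bv_k=\bv_{k-1}+p_k\bz_k,\qquad\text{where } p_k:=\tfrac12(1+r_k)w_k.
\end{align*}
\end{definition}

Condition (A3) restates \eqref{eq:law}. We call $p_k$ the \emph{impulse}. The first $N$ collisions of any evolution form a collision sequence; collisions of disjoint pairs that occur at the same time may be listed in any order.

A set of consecutive collisions will be called a \emph{block}. A block is itself a collision sequence. If a subfamily of the balls does not collide with the remaining balls in a block, then the collisions within that subfamily form a collision sequence for a smaller number of balls. We may add a common vector to all velocities, or rescale time, without changing $N$ or the numbers $r_k$.

Since $|\bz_k|^2=2$, we have $\bz_k\cdot\bv_k=r_kw_k\geq0$. Hence, for every $\bb\in\R^{dn}$,
\begin{align}\label{eq:energy}
|\bv_{k-1}-\bb|^2-|\bv_k-\bb|^2
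&=-p_k\bz_k\cdot(\bv_{k-1}+\bv_k-2\bb)\\
&=p_k\big((1-r_k)w_k+2\bz_k\cdot\bb\big).\notag
\end{align}
Taking $\bb=0$, we see that $|\bv_k|$ is non-increasing in $k$.

\section{A monotone functional}\label{se:functional}

For a configuration $\bx$ with distinct centers, let $\ba(\bx)$ be the gradient of the convex function $\sum_e|x^e|$. Its components are
\begin{align*}
a^i(\bx)=\sum_{l\ne i}\frac{x^i-x^l}{|x^i-x^l|}.
\end{align*}

\begin{remark}
The functional $\ba(\bx)\cdot\bv$ is an average of the functionals in \cite[Sect.~2]{BD}. Suppose that the total momentum is zero. For a unit vector $\omega$, let $F^m_\omega$ be the sum of $v^i\cdot\omega$ over the $m$ balls with the smallest values of $x^i\cdot\omega$. These are the quantities shown in \cite{BD} to be non-increasing. In the absence of ties,
\begin{align*}
-2\sum_{m=1}^nF^m_\omega=\sum_e\operatorname{sgn}(x^e\cdot\omega)\,v^e\cdot\omega,
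\end{align*}
and the average of the right hand side over $\omega$ is a positive multiple of $\ba(\bx)\cdot\bv$. The same expression is a particle analogue of the interaction Morawetz functional from the theory of dispersive equations.
\end{remark}

\begin{lemma}\label{le:a}
We have $|\ba(\bx)|\leq n^{3/2}$, and $x^e\cdot a^e(\bx)\geq2|x^e|$ for every pair $e$.
\end{lemma}

\begin{proof}
The first claim holds because $|a^i|\leq n$. Let $\phi(y)=y/|y|$. For $e=(i,j)$,
\begin{align*}
a^e=2\phi(x^e)+\sum_{l\ne i,j}\big(\phi(x^i-x^l)-\phi(x^j-x^l)\big).
\end{align*}
Every term of the sum has a non-negative scalar product with $x^e$, because
$(\phi(y)-\phi(y'))\cdot(y-y')=(|y|+|y'|)(1-\phi(y)\cdot\phi(y'))\geq0$.
\end{proof}

For elastic balls, an estimate of the same order as \eqref{eq:impulse} below is due to Serre \cite{Ser}, who used compensated integrability. See \cite{Den} for related virial estimates.

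\begin{lemma}\label{le:impulse}
Every collision sequence for at most $n$ balls satisfies
\begin{align}\label{eq:impulse}
p_1+\dots+p_N\leq n^{3/2}|\bv_0|.
\end{align}
If $r_k\geq1-\frac12n^{-3/2}$ for all $k$ then $|\bv_N|\geq|\bv_0|/2$.
\end{lemma}

\begin{proof}
Between collisions, $\ba(\bx(t))\cdot\bv_k$ is the derivative of a convex function of $t$, so it does not decrease. At the $k$-th collision it jumps by $p_k\,\ba(\bx(t_k))\cdot\bz_k\geq2p_k$, by Lemma \ref{le:a}. Its absolute value never exceeds $n^{3/2}|\bv_0|$. This proves \eqref{eq:impulse}.

We have $w_k\leq\sqrt2\,|\bv_0|$. Under the extra assumption, \eqref{eq:energy} and \eqref{eq:impulse} give
\[
|\bv_0|^2-|\bv_N|^2=\sum_k(1-r_k)w_kp_k\leq\frac{\sqrt2}{2}|\bv_0|^2\leq\frac34|\bv_0|^2.\qedhere
\]
\end{proof}

\section{Collisions in a short time interval}\label{se:local}

We will cut a collision sequence into rounds, in each of which all the relevant pairs collide. The point is that the total impulse in one round controls the total impulse in the whole past and in the whole future. This limits the number of rounds. The concluding induction on the number of pairs is a standard device; compare \cite{BFK,ABD}. When the contact vector of each pair is frozen, (A3) is a step of the relaxation method for linear inequalities, whose finite termination for nearly reflecting steps was studied by Goffin \cite{Gof}.

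\begin{theorem}\label{th:local}
Let $A\geq5$. Consider a collision sequence such that

{\rm(a)} $1-r_k\leq1/(2A)$ for all $k$,

{\rm(b)} $(t_N-t_1)|\bv_0|\leq1/(8A)$,

{\rm(c)} there is $\ba\in\R^{dn}$ with $|\ba|\leq A$ and $\ba\cdot\bz_k\geq1$ for all $k$.

\noindent
If at most $m$ distinct pairs occur among $e_1,\dots,e_N$ then $N<(97A^4)^m$.
\end{theorem}

\begin{proof}
\emph{Step 1}.
Let $E=\{e_1,\dots,e_N\}$. For $0\leq k\leq l\leq N$, let $P(k,l)=p_{k+1}+\dots+p_l$. We call $(k,l]$ \emph{complete} if $\{e_{k+1},\dots,e_l\}=E$. By (c),
\begin{align}\label{eq:P}
P(k,l)\leq\ba\cdot(\bv_l-\bv_k)\leq A|\bv_l-\bv_k|.
\end{align}

Let $e\in E$. This pair touches at some time, so (b) gives
\begin{align}\label{eq:three}
|x^e(t)|\leq2+\sqrt2/(8A)<3\qquad\text{for } t\in[t_1,t_N].
\end{align}
Consider the quantity $x^e\cdot v^e$. Between collisions its derivative is $|v^e|^2\geq0$. At a collision of the pair $e$ it jumps from a negative value to a non-negative one. If $e_j\ne e$ then the $j$-th collision changes $v^e$ by at most $p_j$, so it decreases $x^e\cdot v^e$ by at most $3p_j$. It follows that for $k\geq1$ and all $e\in E$,
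\begin{align}
x^e(t_k)\cdot v^e_k&\leq3P(k,l)&&\text{if $(k,l]$ is complete},\label{eq:up}\\
x^e(t_k)\cdot v^e_k&\geq-3P(0,k)&&\text{if $(0,k]$ is complete}.\label{eq:down}
\end{align}

We also need to control the rotation of the contact vectors. Suppose that $1\leq j\leq j'\leq N$, $U\leq2|\bv_0|$, and $|\bv_h-\bv_k|\leq U$ for $j\leq h\leq j'$. For these $h$ we have $v^e_h\cdot v^e_k\geq-\frac14|v^e_h-v^e_k|^2\geq-U^2/2$. By (b),
\begin{align}\label{eq:curv}
\big(x^e(t_{j'})-x^e(t_j)\big)\cdot v^e_k
=\sum_{h=j}^{j'-1}(t_{h+1}-t_h)\,v^e_h\cdot v^e_k
\geq-(t_N-t_1)\frac{U^2}2\geq-\frac U{8A}.
\end{align}

\bigskip
\emph{Step 2}.
We will show that if $k\geq1$ and $(k,l]$ is complete then
\begin{align}\label{eq:past}
P(0,k)\leq24A^2P(k,l).
\end{align}
Let $U=\max_{0\leq h\leq k}|\bv_h-\bv_k|$, so that $0<U\leq2|\bv_0|$. Consider $1\leq j\leq k$ and let $e=e_j$. By \eqref{eq:curv} and \eqref{eq:up},
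\begin{align*}
2\bz_j\cdot\bv_k=x^e(t_j)\cdot v^e_k\leq x^e(t_k)\cdot v^e_k+\frac U{8A}\leq3P(k,l)+\frac U{8A}.
\end{align*}
We have $\sqrt2\,p_j=|\bv_j-\bv_{j-1}|\leq2U$ and $r_j\geq0.9$. Hence $w_j=2p_j/(1+r_j)\leq3U/2$, and (a) gives $(1-r_j)w_j\leq3U/(4A)$.

Let $h$ attain the maximum in the definition of $U$. We sum \eqref{eq:energy}, with $\bb=\bv_k$, over the collisions $h+1,\dots,k$. Since $P(h,k)\leq AU$ by \eqref{eq:P}, we get
\begin{align*}
U^2=\sum_{j=h+1}^kp_j\big((1-r_j)w_j+2\bz_j\cdot\bv_k\big)
\leq AU\left(\frac{7U}{8A}+3P(k,l)\right).
\end{align*}
Thus $U\leq24AP(k,l)$. By \eqref{eq:P} again, $P(0,k)\leq AU$, and \eqref{eq:past} follows.

\bigskip
\emph{Step 3}.
Next we show that if $(0,k]$ is complete then
\begin{align}\label{eq:future}
P(k,N)\leq4A^2P(0,k).
\end{align}
This time let $U=\max_{k\leq h\leq N}|\bv_h-\bv_k|$, and let $h$ attain the maximum. For $j>k$, \eqref{eq:curv} and \eqref{eq:down} give $-2\bz_j\cdot\bv_k\leq3P(0,k)+U/(8A)$. We sum \eqref{eq:energy} over the collisions $k+1,\dots,h$. The terms $(1-r_j)w_j$ now have a favorable sign, so
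\begin{align*}
U^2\leq-\sum_{j=k+1}^h2p_j\,\bz_j\cdot\bv_k\leq AU\left(3P(0,k)+\frac U{8A}\right).
\end{align*}
Hence $U\leq4AP(0,k)$. Since $P(k,N)\leq AU$, we obtain \eqref{eq:future}.

\bigskip
\emph{Step 4}.
Let $k_0=0$. Let $k_i$ be the least index such that $(k_{i-1},k_i]$ is complete, for as long as there is one. This defines $k_1<\dots<k_q$ for some $q\geq1$. By \eqref{eq:past} and \eqref{eq:future},
\begin{align*}
(q-1)\frac{P(0,k_1)}{24A^2}\leq\sum_{i=2}^qP(k_{i-1},k_i)\leq P(k_1,N)\leq4A^2P(0,k_1).
\end{align*}
Since $P(0,k_1)>0$, we have $q+1\leq96A^4+2\leq97A^4$.

Let $N_m$ be the supremum of the lengths of collision sequences that satisfy (a)--(c) and involve at most $m$ pairs, with $N_0=0$. If we remove the collisions $k_1,\dots,k_q$, at most $q+1$ blocks remain. Each involves at most $m-1$ pairs, and each satisfies (a)--(c) because $|\bv_k|\leq|\bv_0|$. Therefore $N+1\leq(q+1)(N_{m-1}+1)$. By induction, $N_m+1\leq(97A^4)^m$.
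\end{proof}

\begin{remark}\label{re:shift}
The proof does not use (A1), nor any relation between the vectors $x^e$ for different pairs. So the theorem remains true if each $x^e$ in (A3) is replaced by $x^e+c_e$, with a constant $c_e\in\R^d$. We will use this on the torus.
\end{remark}

\begin{corollary}\label{co:short}
Let $A=n^{3/2}$. A collision sequence for at most $n$ balls that satisfies {\rm(a)} and {\rm(b)} has length less than $B:=(97n^6)^{n(D-1)/2}$.
\end{corollary}

\begin{proof}
We have $A\geq5$ because $n\geq3$. Let $\ba=\ba(\bx(t_1))$. By Lemma \ref{le:a}, $|\ba|\leq A$ and, for $e=e_k$,
\begin{align*}
2\,\ba\cdot\bz_k\geq x^e(t_1)\cdot a^e-|x^e(t_k)-x^e(t_1)|\,|a^e|\geq4-\frac{\sqrt2}{8A}\sqrt2A>2.
\end{align*}
So (c) holds. By \eqref{eq:three}, a ball and all of its collision partners lie, at time $t_1$, in a ball of radius 4. Comparing volumes, we see that each ball has at most $D-1$ partners. Thus at most $n(D-1)/2$ pairs occur, and Theorem \ref{th:local} applies.
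\end{proof}

\section{The number of collisions is bounded}\label{se:number}

The following induction is modeled on \cite[Sect.~5]{BD}. The monotonicity of angles used there is replaced by Lemma \ref{le:impulse}.

\begin{proof}[Proof of Theorem \ref{th:bound}]
Fix $n$, and let $A$ and $B$ be as in Corollary \ref{co:short}. For $m\leq n$, let $K(m)$ be the supremum of the lengths of collision sequences for at most $m$ balls in which $1-r_k\leq1/(2A)$ for all $k$. We have $K(1)=0$.

\bigskip
\emph{Step 1}.
Consider such a sequence for $m\geq2$ balls. We may assume that the total momentum is zero and $|\bv_0|=1$. By Lemma \ref{le:impulse}, the sum of the impulses is at most $A$, and $1/2\leq|\bv_k|\leq1$ for all $k$.

We group the collisions according to the value of $\lfloor8A(p_1+\dots+p_k)\rfloor$. There are at most $8A^2+1\leq9n^3$ groups, and each is a block. Fix one of them, consisting of the collisions $k,\dots,l$. Then $p_{k+1}+\dots+p_l<1/(8A)$, so for every ball $i$,
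\begin{align}\label{eq:frozen}
|v^i_h-v^i_k|<1/(8A)\qquad\text{for } k\leq h\leq l.
\end{align}

\bigskip
\emph{Step 2}.
One of the vectors $v^i_k$ has length at least $1/(2\sqrt n)$. Let $\omega$ be its direction. Since the momentum is zero, some $v^j_k\cdot\omega$ is negative. So when the numbers $v^i_k\cdot\omega$ are arranged in increasing order, two consecutive ones differ by at least $1/(2A)$. This gap divides the balls into non-empty subfamilies $I$ and $J$ with $(v^i_k-v^j_k)\cdot\omega\geq1/(2A)$ for $i\in I$ and $j\in J$.

For such $i$ and $j$, \eqref{eq:frozen} shows that $(x^i(t)-x^j(t))\cdot\omega$ increases at rate at least $1/(4A)$ on $[t_k,t_l]$. The two balls can touch only when this function lies in $[-2,2]$. Hence their collisions in our group occur in a time interval of length at most $16A$.

Divide the time axis into half-open cells of length $1/(8A)$. Mark each cell that contains a collision of our group between $I$ and $J$. The number of marked cells is at most $(n^2/4)(128A^2+1)\leq33n^5$. By Corollary \ref{co:short}, each contains fewer than $B$ collisions. The remaining collisions of the group form at most $34n^5$ blocks. In these blocks $I$ and $J$ do not interact, so each has at most $2K(m-1)$ collisions.

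\bigskip
\emph{Step 3}.
Summing over the groups, we obtain
\begin{align*}
K(m)\leq9n^3\big(33n^5B+68n^5K(m-1)\big),
\end{align*}
and so $K(m)+B\leq612n^8(K(m-1)+B)$. For $n\geq3$ we have $612\leq n^6$, $97\leq n^5$ and $D\geq3$. Therefore
\[
K(n)+B\leq(612n^8)^{n-1}B\leq n^{14n+11n(D-1)/2}\leq n^{9Dn}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:visco}]
Consider the first $N$ collisions, and suppose that $s$ of them have impact speed greater than $w_*$. Each of these has impulse greater than $w_*/2$. The estimate \eqref{eq:impulse} holds for arbitrary restitution coefficients, so $s\leq2n^{3/2}|\bv(0)|/w_*$. The other collisions form at most $s+1$ blocks, each of length at most $K(n)\leq n^{9Dn}-1$. Hence $N<(s+1)n^{9Dn}$.
\end{proof}

\section{Collapsing rings}\label{se:ring}

We first find a self-similar collapse for the dynamics linearized at a regular polygon, and then correct it to an exact evolution. Self-similar solutions with a periodic order of collisions are the usual source of collapse on the line; see \cite{BM,BC,CKZ}. Linearization at a configuration of touching balls was used for finitely many elastic collisions in \cite{BD19,BI}.

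In this section $0<r\leq1-26n^{-3/2}$, which forces $n\geq9$. Let $\theta=2\pi/n$, so that $\cos\theta>0$, and let
\begin{align*}
f(\zeta)=\frac{2-(\zeta+\zeta^{n-1})\cos\theta}{1-\zeta^n},\qquad0\leq\zeta<1.
\end{align*}

\begin{lemma}\label{le:roots}
There exist $0<\mu<\lambda<1$ such that $f(\mu)=f(\lambda)=2/(1+r)$.
\end{lemma}

\begin{proof}
We have $f(0)=2>2/(1+r)$ and $f(\zeta)\to\infty$ as $\zeta\to1$. So it is enough to find $\zeta$ with $f(\zeta)-1<(1-r)/(1+r)$. Let $\zeta=e^{-s}$ with $s=2\pi n^{-3/2}$, so that $\theta^2=ns^2$. We use the inequalities $\zeta+\zeta^{n-1}\leq1+\zeta^n$ and $\coth u\leq1/u+u/3$ to get
\begin{align}\label{eq:f}
f(\zeta)-1&=\frac{(1-\zeta)(1-\zeta^{n-1})+(1-\cos\theta)(\zeta+\zeta^{n-1})}{1-\zeta^n}\\
&\leq s+\frac{\theta^2}2\coth\frac{ns}2\leq4\pi n^{-3/2}\left(1+\frac{\pi^2}{6n}\right).\notag
\end{align}
On the other hand,
\begin{align*}
\frac{1-r}{1+r}\geq\frac{13n^{-3/2}}{1-13n^{-3/2}}\geq13n^{-3/2}\left(1+13n^{-3/2}\right).
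\end{align*}
This exceeds the right hand side of \eqref{eq:f}. Indeed, if $n\leq60$ then $\pi^2/(6n)\leq13n^{-3/2}$, and $4\pi<13$. If $n>60$ then $4\pi(1+\pi^2/(6n))<13$.
\end{proof}

The next lemma is an instance of the classical Lyapunov--Perron argument. It requires no assumption on the spectrum of the linearization.

\begin{lemma}\label{le:perron}
Let $F$ be a $C^1$ map from a neighborhood of $(0,Y_*)$ in $\R\times\R^q$ to $\R^q$, with $F(0,Y_*)=Y_*$, and let $0<\mu<1$. For every small $\eta>0$ there is a sequence $Y_k\to Y_*$ such that $Y_{k+1}=F(\eta\mu^k,Y_k)$ for $k\geq0$.
\end{lemma}

\begin{proof}
We may assume that $Y_*=0$. Let $M=\partial_YF(0,0)$ and $G(\eta,Y)=F(\eta,Y)-MY$. Choose $\rho\in(\mu,1)$ which is not the modulus of an eigenvalue of $M$. Let $\Pi_-$ and $\Pi_+$ be the spectral projections for the eigenvalues of modulus less than $\rho$ and greater than $\rho$, respectively. On the Banach space of sequences with $\|h\|=\sup_{k\geq0}\rho^{-k}|h_k|<\infty$, define
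\begin{align*}
(Rh)_k=\sum_{0\leq l<k}M^{k-1-l}\Pi_-h_l-\sum_{l\geq k}M^{k-1-l}\Pi_+h_l,
\end{align*}
where negative powers of $M$ are taken on the range of $\Pi_+$. The operator $R$ is bounded and $(Rh)_{k+1}=M(Rh)_k+h_k$.

Choose $\delta>0$ so that $\|\partial_YG\|\leq1/(2\|R\|)$ when $|\eta|,|Y|\leq\delta$. The map $(Y_k)\mapsto R\big((G(\eta\mu^k,Y_k))_k\big)$ is $\frac12$-Lipschitz on the closed ball of radius $\delta$. Since $|G(\eta\mu^k,0)|\leq C\eta\rho^k$, it maps this ball to itself for small $\eta$. Its fixed point is the required sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ring}]
It is enough to consider $d=2$, because a planar evolution is also an evolution in $\R^d$. We label the balls by integers modulo $n$.

\bigskip
\emph{Step 1}.
Let $\bx_*$ be the configuration of vertices of a regular $n$-gon with side 2 and center 0, labeled counterclockwise. Neighboring balls touch and no other balls do. In this proof $\bz_k$, $k\in\Z$, will denote the contact vectors of the polygon, that is,
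\begin{align*}
\bz_k\cdot\by=\tfrac12(x_*^{k+1}-x_*^k)\cdot(y^{k+1}-y^k).
\end{align*}
The product $\bz_k\cdot\bz_l$ equals 2 if $l\equiv k$, it equals $-\cos\theta$ if $l\equiv k\pm1$, and it vanishes otherwise. Let $Q$ be the orthogonal map of $\R^{2n}$ for which $(Q\by)^j$ is $y^{j+1}$ rotated by $-\theta$. It is a symmetry of the dynamics, $Q\bx_*=\bx_*$ and $Q\bz_{k+1}=\bz_k$.

For $0<\zeta<1$, let $W_k(\zeta)=\sum_{l\geq k}\zeta^l\bz_l$. Then
\begin{align}\label{eq:W}
\bz_k\cdot W_k(\zeta)=\zeta^kf(\zeta),\qquad QW_{k+1}(\zeta)=\zeta W_k(\zeta).
\end{align}
Take $\mu<\lambda$ from Lemma \ref{le:roots}. The times $s_k=-(\mu/\lambda)^k$, $k\in\Z$, increase to 0. Define
\begin{align*}
\xi(t)=-W_k(\mu)-tW_k(\lambda)\qquad\text{for } s_{k-1}\leq t\leq s_k.
\end{align*}
This path is continuous because $\mu^k+s_k\lambda^k=0$. Its velocity jumps by $\lambda^k\bz_k$ at time $s_k$. By \eqref{eq:W} and Lemma \ref{le:roots},
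\begin{align}\label{eq:lin}
\bz_k\cdot\xi(s_k)=0,\qquad\bz_k\cdot\xi'(s_k-)=-\frac{2\lambda^k}{1+r},\qquad\bz_k\cdot\xi'(s_k+)=\frac{2r\lambda^k}{1+r}.
\end{align}
The function $\bz_k\cdot\xi(t)$ vanishes at $s_k$ and $s_{k+n}$. It is concave between these times, since $\bz_k\cdot\bz_l\leq0$ for $k<l<k+n$, and its initial slope is positive. Hence
\begin{align}\label{eq:gap}
\bz_k\cdot\xi(t)>0\qquad\text{for } s_k<t<s_{k+n}.
\end{align}

\bigskip
\emph{Step 2}.
We now describe one flight and one collision of the true dynamics in rescaled coordinates. For $\eta\in\R$ and $X\in\R^{2n}$, let
\begin{align*}
g_j(\eta,X)=\bz_j\cdot X+\tfrac14\eta\,|X^{j+1}-X^j|^2.
\end{align*}
If $\eta>0$ and $\bx=\bx_*+\eta X$ then $|x^{j+1}-x^j|^2=4+4\eta g_j(\eta,X)$. So balls $j$ and $j+1$ touch exactly when $g_j=0$, and in that case $\nabla_Xg_j$ is their contact vector.

Let $Y_*=(\xi(s_{-1}),-W_0(\lambda))$ and $\tau_*=s_0-s_{-1}$. By \eqref{eq:lin} and the implicit function theorem, there is a smooth function $\tau(\eta,X,V)$, defined near $(0,Y_*)$, such that $g_0(\eta,X+\tau V)=0$ and $\tau(0,Y_*)=\tau_*$. Put
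\begin{align*}
\widehat X=X+\tau V,\qquad\bz=\nabla_Xg_0(\eta,\widehat X),\qquad\widehat V=V-\tfrac12(1+r)(\bz\cdot V)\bz,
\end{align*}
and define the smooth map
\begin{align*}
F(\eta,X,V)=\big(\mu^{-1}Q\widehat X,\ \lambda^{-1}Q\widehat V\big).
\end{align*}
At the point $(0,Y_*)$ we have $\widehat X=\xi(s_0)=-W_1(\mu)-s_0W_1(\lambda)$ and, by \eqref{eq:lin}, $\widehat V=-W_1(\lambda)$. Since $s_0\lambda/\mu=s_{-1}$, it follows from \eqref{eq:W} that $F(0,Y_*)=Y_*$.

Lemma \ref{le:perron} gives $\eta>0$ and $Y_k=(X_k,V_k)\to Y_*$ such that $Y_{k+1}=F(\eta_k,Y_k)$, where $\eta_k=\eta\mu^k$. Let $\tau_k=\tau(\eta_k,Y_k)$, so that $\tau_k\to\tau_*>0$.

\bigskip
\emph{Step 3}.
For large $k$, let the $k$-th flight be the segment
\begin{align*}
Q^{-k}\big(\bx_*+\eta_k(X_k+\sigma V_k)\big),\qquad0\leq\sigma\leq\tau_k,
\end{align*}
traversed with velocity $\lambda^kQ^{-k}V_k$. By the definition of $F$, each flight ends where the next one starts. At that point balls $k$ and $k+1$ touch, and the two velocities are related by \eqref{eq:law}. The $k$-th flight lasts for time $\eta(\mu/\lambda)^k\tau_k$, and these durations are summable.

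It remains to check that the colliding balls approach each other and that there are no other contacts. Balls which are not neighbors stay apart for large $k$, because the configuration tends to $\bx_*$. For neighbors, consider the quadratic polynomials
\begin{align*}
\psi_{j,k}(\sigma)=g_j(\eta_k,X_k+\sigma V_k),\qquad j=1-n,\dots,-1,0.
\end{align*}
As $k\to\infty$, the coefficients of $\psi_{j,k}$ converge to those of the affine function $\psi_j$ that equals $\bz_j\cdot\xi(s_{-1}+\sigma)$ on $[0,\tau_*]$. There are three cases, in each of which we take $k$ large.

If $j\leq-2$ then $\psi_j>0$ on $[0,\tau_*]$ by \eqref{eq:gap}. So $\psi_{j,k}>0$ on $[0,\tau_k]$.

The slope of $\psi_{-1}$ is positive by \eqref{eq:lin}, and $\psi_{-1,k}(0)=0$ because the flight starts at the previous contact. So $\psi_{-1,k}>0$ on $(0,\tau_k]$.

The slope of $\psi_0$ is negative by \eqref{eq:lin}, and $\psi_{0,k}(\tau_k)=0$. So $\psi_{0,k}>0$ on $[0,\tau_k)$, and the impact speed at the end of the flight is positive.

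Thus, if we start at an interior point of a flight with a sufficiently large index, the subsequent flights form an evolution with all the required properties.
\end{proof}

\begin{remark}
The proof uses only $n\geq9$, $r>0$ and the conclusion of Lemma \ref{le:roots}. So \eqref{eq:f} shows that $\limsup_{n\to\infty}n^{3/2}(1-r_c(n,d))\leq8\pi$ for $d\geq2$.
\end{remark}

\section{The torus and global evolutions}\label{se:global}

On a torus, Lemma \ref{le:a} is not available. We will obtain condition (c) of Theorem \ref{th:local} by compactness. The obstruction is a family of contacts that can carry compressive forces in equilibrium. The link between such families and critical values is known from the study of configuration spaces of hard balls \cite{BBK}.

\begin{proof}[Proof of Theorem \ref{th:torus}]
\emph{Step 1}.
Represent a configuration by $\bx\in[0,L)^{dn}$. A pair $e$ is in contact if $|x^e+L\ell_e|=2$ for some $\ell_e\in\Z^d$. Since $L>4$, this $\ell_e$ is unique, and it belongs to $\{-1,0,1\}^d$. The contact vector $\bz_e$ is given by $\bz_e\cdot\by=\frac12(x^e+L\ell_e)\cdot y^e$.

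Call $L$ exceptional if, for some configuration, 0 lies in the convex hull of the contact vectors. Suppose that $\sum_{e\in E}\sigma_e\bz_e=0$ with $\sum_{e\in E}\sigma_e=1$. Consider the polynomial
\begin{align*}
H(\by,\beta)=\sum_{e\in E}\beta_e|y^e+\ell_e|^2
\end{align*}
on the affine space $\R^{dn}\times\{\beta:\sum_e\beta_e=1\}$. At the point $(\bx/L,\sigma)$, its gradient in $\by$ is $(4/L)\sum_e\sigma_e\bz_e=0$. Its derivative in $\beta$ along the affine space also vanishes, because all the squares equal $4/L^2$. So $4/L^2$ is a critical value of $H$.

The set of critical values of a polynomial is semialgebraic, and it has measure zero by Sard's theorem, so it is finite. There are finitely many choices of $E$ and $(\ell_e)$. Hence only finitely many $L$ are exceptional.

\bigskip
\emph{Step 2}.
Suppose that $L$ is not exceptional. By the separation theorem, for each configuration there is a vector $\ba$ with $\ba\cdot\bz\geq2$ for all of its contact vectors $\bz$. Then $\ba\cdot\bz\geq1$ for all contact vectors of all nearby configurations. The space of configurations is compact. Taking a finite subcover and its Lebesgue number, we find $A\geq5$ such that for every set of configurations of diameter at most $1/(8A)$, a single $\ba$ with $|\ba|\leq A$ satisfies $\ba\cdot\bz\geq1$ for all their contact vectors. We may also assume that $1/A<L-4$. Let $\eps_L=1/(2A)$.

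Consider an evolution with $\bv(0)\ne0$, lifted to $\R^{dn}$, and a finite block of its collisions in a time interval of length $1/(8A|\bv(0)|)$. During this interval each $x^e$ moves by less than $L-4$, so all contacts of the pair $e$ use the same lattice vector. Thus Remark \ref{re:shift} applies, and conditions (b) and (c) hold.

By \eqref{eq:P}, which uses only (c), the sum of the impulses in the block is at most $2A|\bv(0)|$. So at most $4A|\bv(0)|/w_*$ of its collisions have impact speed greater than $w_*$. When these are removed, each remaining block satisfies (a), and so has length less than $(97A^4)^{n^2}$. This bounds the number of collisions in every time interval of the given length.
\end{proof}

The inelastic flow does not preserve Lebesgue measure. Once collapse is excluded, however, we need only that preimages of null sets are null.

\begin{proof}[Proof of Corollary \ref{co:alex}]
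Let $\Phi_t(\bx,\bv)=(\bx+t\bv,\bv)$. Let $\Sigma_-$ and $\Sigma_+$ be the sets of states in which exactly one pair is in contact, with negative and positive normal relative velocity, respectively. These are smooth hypersurfaces transversal to the free flow. So $(\zeta,t)\mapsto\Phi_t\zeta$ is a local diffeomorphism on $\Sigma_\pm\times\R$. The collision map $C:\Sigma_-\to\Sigma_+$ changes only the normal relative velocity, from $-w$ to $wr(w)$. By our assumption, it is a $C^1$ diffeomorphism onto its image.

Call a contact regular if the incoming state is in $\Sigma_-$. Let $Z_k$ be the set of states without contacts whose evolution has $k$ regular contacts followed by an irregular one. We will show by induction that every $Z_k$ is null.

A first contact is irregular if it is grazing or involves two pairs. A grazing contact of a pair $e$ requires $(x^e\cdot v^e)^2=|v^e|^2(|x^e|^2-4)$, which is a non-trivial polynomial equation. Suppose next that two distinct pairs $e$ and $e'$ first touch at the same time. Choose a ball $i$ that belongs to $e$ but not to $e'$, and fix all the data except $v^i$. Then the time of first contact of $e'$ is determined, and $v^i$ must lie on a sphere. On the torus we take countable unions of these conditions over lattice vectors. Thus $Z_0$ is null.

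Suppose that $Z_k$ is null. Then so is $\{(\zeta,t)\in\Sigma_+\times\R:\Phi_t\zeta\in Z_k\}$. By Fubini's theorem, the set $S$ of those $\zeta\in\Sigma_+$ for which $\Phi_t\zeta\in Z_k$ for all small $t>0$ is null in $\Sigma_+$. Hence $C^{-1}S$ is null in $\Sigma_-$. Since $Z_{k+1}\subset\{\Phi_t\zeta:\zeta\in C^{-1}S,\ t<0\}$, the set $Z_{k+1}$ is null.

So for almost every initial condition all contacts are regular, and the evolution continues uniquely through each of them. The collision times cannot accumulate, by Theorem \ref{th:visco} in $\R^d$ and by Theorem \ref{th:torus} on the torus.
\end{proof}

\begin{thebibliography}{GSB+98}

\bibitem[ABD18]{ABD} J.~S. Athreya, K. Burdzy and M. Duarte. On pinned billiard balls and foldings. arXiv:1807.08320.

\bibitem[AL09]{AL} R.~J. Alonso and B. Lods. Free cooling and high-energy tails of granular gases with variable restitution coefficient. arXiv:0911.1244.

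\bibitem[Ale76]{Ale} R. Alexander. Time evolution for infinitely many hard spheres. \emph{Comm. Math. Phys.}, 49:217--232, 1976.

\bibitem[BBK14]{BBK} Y. Baryshnikov, P. Bubenik and M. Kahle. Min-type Morse theory for configuration spaces of hard spheres. \emph{Int. Math. Res. Not.}, 2014.

\bibitem[BC99]{BC} D. Benedetto and E. Caglioti. The collapse phenomenon in one-dimensional inelastic point particle systems. \emph{Physica D}, 132:457--475, 1999.

\bibitem[BD18]{BD} K. Burdzy and M. Duarte. On the number of hard ball collisions. arXiv:1804.04650.

\bibitem[BD19]{BD19} K. Burdzy and M. Duarte. A lower bound for the number of elastic collisions. \emph{Comm. Math. Phys.}, 372:679--711, 2019.

\bibitem[BFK98]{BFK} D. Burago, S. Ferleger and A. Kononenko. Uniform estimates on the number of collisions in semi-dispersing billiards. \emph{Ann. of Math. (2)}, 147:695--708, 1998.

\bibitem[BI18]{BI} D. Burago and S. Ivanov. Examples of exponentially many collisions in a hard ball system. arXiv:1809.02800.

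\bibitem[BM90]{BM} B. Bernu and R. Mazighi. One-dimensional bounce of inelastically colliding marbles on a wall. \emph{J. Phys. A}, 23:5745--5754, 1990.

\bibitem[Bur21]{Bur} K. Burdzy. An improved upper bound on the number of billiard ball collisions. arXiv:2107.10362.

\bibitem[CD25]{CD} R. Castorrini and T. Dolmaire. Four collapsing one-dimensional particles: a dynamical system approach of the spherical billiard reduction. arXiv:2512.24812.

\bibitem[CGM95]{CGM} P. Constantin, E. Grossman and M. Mungan. Inelastic collisions of three particles on a line as a two-dimensional billiard. \emph{Physica D}, 83:409--420, 1995.

\bibitem[CKZ22]{CKZ} B. Chazelle, K. Karntikoon and Y. Zheng. A geometric approach to inelastic collapse. \emph{J. Comput. Geom.}, 13, 2022.

\bibitem[Den16]{Den} R. Denlinger. Virial estimates for hard spheres. arXiv:1605.00607.

\bibitem[DH24]{DH} T. Dolmaire and E. H\"ubner-Rosenau. One-dimensional inelastic collapse of four particles: asymmetric collision sequences and spherical billiard reduction. arXiv:2411.10324.

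\bibitem[DV24a]{DV1} T. Dolmaire and J.~J.~L. Vel\'azquez. Collapse of inelastic hard spheres in dimension $d\geq2$. arXiv:2402.13803.

\bibitem[DV24b]{DV2} T. Dolmaire and J.~J.~L. Vel\'azquez. An Alexander-like theorem for a particle model with inelastic collisions. arXiv:2403.02162.

\bibitem[Gof80]{Gof} J.-L. Goffin. The relaxation method for solving systems of linear inequalities. \emph{Math. Oper. Res.}, 5:388--414, 1980.

\bibitem[GSB+98]{GSB} D. Goldman, M.~D. Shattuck, C. Bizon, W.~D. McCormick, J.~B. Swift and H.~L. Swinney. Absence of inelastic collapse in a realistic three ball model. \emph{Phys. Rev. E}, 57:4831, 1998.

\bibitem[MY92]{MY92} S. McNamara and W.~R. Young. Inelastic collapse and clumping in a one-dimensional granular medium. \emph{Phys. Fluids A}, 4:496--504, 1992.

\bibitem[MY94]{MY94} S. McNamara and W.~R. Young. Inelastic collapse in two dimensions. \emph{Phys. Rev. E}, 50:R28--R31, 1994.

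\bibitem[Ser20]{Ser} D. Serre. Hard spheres dynamics: weak vs strong collisions. arXiv:2002.09157.

\bibitem[SK89]{SK} K. Shida and T. Kawai. Cluster formation by inelastically colliding particles in one-dimensional space. \emph{Physica A}, 162:145--160, 1989.

\bibitem[Vas79]{Vas} L.~N. Vaserstein. On systems of particles with finite-range and/or repulsive interactions. \emph{Comm. Math. Phys.}, 69:31--56, 1979.

\bibitem[ZK96]{ZK} T. Zhou and L.~P. Kadanoff. Inelastic collapse of three particles. \emph{Phys. Rev. E}, 54:623--628, 1996.

\end{thebibliography}

\end{document}
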